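\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\of}{\mathcal{O}}
\newcommand{\mm}{\mathfrak{m}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title[Automorphisms of surfaces over the integers]{Smooth surfaces over the integers with non-finitely generated automorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

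\begin{abstract}
We construct smooth projective surfaces over $\Z$ whose automorphism groups are not finitely generated and contain elements of positive entropy. From them we obtain rational threefolds with good reduction at every prime whose groups of complex automorphisms are discrete and not finitely generated. The proofs combine the Somos-4 map with the topology of hyperbolic three-manifolds.
\end{abstract}
\maketitle

\section{Introduction}

Smooth projective schemes over $\Z$ are scarce, and describing them is an old problem that goes back to Shafarevich, see \cite{Ma86}. There are no abelian varieties and no K3 surfaces among them by the theorems of Abrashkin and Fontaine \cite{Ab90,Fo85,Fo93}, and no Enriques surfaces by a theorem of Schr\"oer \cite{Sc23}. The standard examples, such as flag varieties and toric varieties, have very tame geometry. The present state of the problem for surfaces is described in \cite{BMP26}.

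\medskip
One measure of the complexity of a projective variety is its automorphism group. Mazur asked whether the group of components of this group is always finitely generated \cite{Ma93}. Over a field the answer is negative. Lesieutre \cite{Le18} found a counterexample of dimension six, defined over $\Q$. Dinh and Oguiso \cite{DO19} found a complex surface birational to a K3 surface, and Dinh, Oguiso and Yu \cite{DOY22} found complex rational varieties in each dimension at least three.

\medskip
Here we settle the question for varieties with good reduction at every prime, where, as far as we know, no counterexample was available in any dimension. We construct a smooth projective scheme $X$ of relative dimension two over $\Z$ such that the group $\Aut(X)$ of automorphisms of this scheme is not finitely generated (Theorem \ref{thm.surface}). The dimension is the smallest possible, since the only smooth projective curve over $\Z$ is $\PP^1_\Z$. The group $\Aut(X)$ contains elements of positive entropy. We also construct a smooth projective scheme $W$ of relative dimension three over $\Z$ such that $\Aut(W_\C)$ is discrete and not finitely generated (Theorem \ref{thm.threefold}). We do not determine the automorphism group of the complex surface $X_\C$.

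\medskip
{\bf Infinite generation without denominators.}
We follow Lesieutre's strategy of starting from a surface with many automorphisms and blowing up in order to pass to a stabilizer. In the papers above, roughly speaking, the stabilizer fails to be finitely generated because it acts on a curve or on a tangent space through an abelian group that contains something like $\Z[1/n]$. This mechanism is not available over $\Z$. The action on jets along a section factors through some $\mathrm{GL}_m(\Z)$, and all abelian subgroups of this group are finitely generated. Instead, we arrange for the automorphism group of the initial surface to be a Kleinian group. The theorems of Scott and Stallings on three-manifolds then show that the stabilizers of long jets cannot be finitely generated. The integral structure also helps, since a well-chosen fibre in characteristic two lets us control all automorphisms of the blowup.

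\medskip
In Section \ref{sec.2} we build the initial surface out of two copies of the Somos-4 map. Section \ref{sec.3} contains the group theory. We obtain the surface $X$ in Section \ref{sec.4} and the threefold $W$ in Section \ref{sec.5}. Section \ref{sec.6} collects the questions that our argument leaves open.

\section{A surface over $\Z$ with automorphisms of positive entropy}\label{sec.2}

Every surface $S$ in this paper is obtained from a smooth projective toric surface over $\Z$ by successively blowing up sections. Such blowups are smooth and projective over $\Z$ and commute with base change. The group $\Pic(S)$ maps isomorphically to the Picard group of every geometric fibre, compatibly with automorphisms, and $\Aut(S)$ is a subgroup of $\Aut(S_\C)$. An automorphism of $S$ that fixes the complex point of a section fixes the section, so it lifts to the blowup.

\medskip
Let $x,y$ be the coordinates on the torus. For a ray of the fan with primitive generator $v=(a,b)$, we denote by $D_v$ the boundary divisor along which $x$ and $y$ have orders $a$ and $b$. We denote by $p_v\subset D_v$ the section where $x^by^{-a}=-1$. A monomial isomorphism given by $A\in\mathrm{GL}_2(\Z)$ takes $p_v$ to $p_{Av}$. The \emph{boundary} of a blowup along some of the $p_v$ is the strict transform of the toric boundary. It is an anticanonical cycle of projective lines, and we call its nodes \emph{corners}. If we blow up a corner, then the reduced preimage of the boundary is again an anticanonical cycle, which we take as the new boundary. See \cite{GHK15} for the general theory of such pairs.

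\medskip
Consider the smooth fan $\Sigma_1$ with rays
$$
(1,0),\ (0,1),\ (-1,1),\ (-2,1),\ (-1,0),\ (0,-1),\ (1,-2),\ (1,-1).
$$
The divisors $D_v$ with $v$ in the set
$$
V_1=\{(1,0),\ (0,1),\ (-2,1),\ (1,-2)\}
$$
have self-intersection $-1$, and the other four have self-intersection $-2$. Let $Y_1$ be the blowup of this toric surface along the four sections $p_v$, $v\in V_1$. Its boundary is a cycle of eight $(-2)$-curves. Hence $-K_{Y_1}$ is nef, has square zero, and is orthogonal to every boundary component.

\medskip
The map in the next lemma is the well-known plane form of the Somos-4 recurrence, see \cite{Ho05}. What we need is its regularity over $\Z$.

\begin{lemma}\label{somos}
The birational map
$$
g_1(x,y)=\Big(y,\ \frac{1+y}{xy^2}\Big)
$$
is an automorphism of $Y_1$. It preserves the boundary and has infinite order.
\end{lemma}

\begin{proof}
We have $g_1=s\circ\iota$ for the involutions $s(x,y)=(y,x)$ and $\iota(x,y)=\big((1+y)/(xy^2),\,y\big)$. The monomial map $s$ preserves $\Sigma_1$ and $V_1$, so it is an automorphism that preserves the boundary. The function $y$ defines a morphism $Y_1\to\PP^1_\Z$, and $\iota$ preserves $y$. We examine $\iota$ over three open sets that cover $\PP^1_\Z$.

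\medskip
Over $\Spec\Z[y^{\pm1}]$, the surface $Y_1$ is the blowup of the trivial $\PP^1$-bundle along $x=1+y=0$. This is the hypersurface $xx'=(1+y)/y^2$ in the trivial $\PP^1\times\PP^1$-bundle, and $\iota$ exchanges $x$ and $x'$.

\medskip
Over $\Spec\Z[y,(1+y)^{-1}]$, the map $\iota$ is the monomial map $x\mapsto x^{-1}y^{-2}$ followed by the multiplication of $x$ by the unit $1+y$. The monomial map acts on rays by $(a,b)\mapsto(-a-2b,b)$. It preserves the upper half of $\Sigma_1$ and exchanges $(0,1)$ and $(-2,1)$. The multiplication is regular on the toric surface over this open set, because it comes from the torus action. It is the identity on the fibre $y=0$, which contains both centers of the blowup. So both maps lift.

\medskip
Over $\Spec\Z[y^{-1},(1+y^{-1})^{-1}]$ the same argument applies to $x\mapsto x^{-1}y^{-1}$ and the unit $1+y^{-1}$. Now the action on rays is $(a,b)\mapsto(-a-b,b)$, which preserves the lower half of $\Sigma_1$ and fixes $(1,-2)$. In all three cases the boundary is preserved.

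\medskip
Finally, let $\theta$ be a root of $\theta^4=\theta+1$ in the interval $(-1,0)$. The point $(\theta,\theta)$ is fixed by $g_1$, and the differential at this point has trace $-(\theta+2)/(\theta+1)<-2$. Therefore $g_1$ has infinite order.
\end{proof}

We get a second copy $(\Sigma_2,V_2,Y_2,g_2)$ of these data by applying the monomial map that acts on rays by $(a,b)\mapsto(a,b-2a)$. Thus
$$
V_2=\{(1,-2),\ (0,1),\ (-2,5),\ (1,-4)\}.
$$
The point of this choice is that $V=V_1\cup V_2$ has exactly six elements. The rays of $\Sigma_1$ and $\Sigma_2$ together are, in cyclic order,
$$
\begin{array}{c}
(1,0),\ (0,1),\ (-1,3),\ (-2,5),\ (-1,2),\ (-1,1),\ (-2,1),\\[.2em]
(-1,0),\ (0,-1),\ (1,-4),\ (1,-3),\ (1,-2),\ (1,-1).
\end{array}
$$
Consecutive vectors have determinant one, so they define a smooth projective toric surface $T$.

\begin{definition}
Let $Y$ be the blowup of $T$ along the six sections $p_v$, $v\in V$. We denote its exceptional divisors by $E_v$ and its boundary by $D=D_1+\cdots+D_{13}$, with the components in cyclic order. Let $\Lambda\subset\Pic(Y)$ be the orthogonal complement of the $D_i$.
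\end{definition}

For $j=1,2$ there is a morphism $Y\to Y_j$. It is obtained by a sequence of blowups of corners, followed by the blowup of the two sections $p_v$ with $v\in V\setminus V_j$.

\begin{proposition}\label{prop.Y}
The surface $Y$ has the following properties.
\begin{enumerate}
\item The matrix $(D_i\cdot D_j)$ is negative definite, and $\Lambda$ has signature $(1,3)$.
\item There is a torsion-free subgroup $G_\C\subset\Aut(Y_\C)$ of finite index that fixes $D_\C$ pointwise and embeds, by its action on $\Lambda$, as a discrete subgroup of $\mathrm{SO}^+(1,3)\cong\mathrm{PSL}_2(\C)$.
\item The group $G_\Z=G_\C\cap\Aut(Y)$ contains a free group of rank two.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f_j$ be the pullback of $-K_{Y_j}$ to $Y$. It is a nef class of square zero in $\Lambda$. We have $f_j\cdot E_v=1$ for $v\in V_j$ and $f_j\cdot E_v=0$ otherwise, so $f_1$ and $f_2$ are not proportional. By the Hodge index theorem, $(f_1+f_2)^2>0$ and the $D_i$ span a negative definite space. They are also linearly independent. Indeed, a relation among them pushes forward to the divisor of a character $m$ on $T$, and intersecting the relation with the $E_v$ gives $\langle m,v\rangle=0$ for all $v\in V$, so $m=0$. Since $\Pic(Y)$ has rank $11+6=17$, we get (1).

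\medskip
An effective divisor with negative definite support is the only member of its linear system. So every automorphism of $Y_\C$ preserves $D_\C$, and the subgroup $\Gamma$ that preserves each component has finite index. Suppose that $g\in\Gamma$ acts trivially on $\Lambda$. Then it acts trivially on $\Pic(Y)$, preserves each $E_v$, and descends to $T_\C$. There it preserves each boundary divisor, so it multiplies $x$ and $y$ by constants. These constants equal $1$, because $g$ fixes $p_{(1,0)}$ and $p_{(0,1)}$. Thus $\Gamma$ acts faithfully on $\Lambda$.

\medskip
Choose a coordinate on $D_i$ with a zero on $D_{i-1}$ and a pole on $D_{i+1}$. An element $g\in\Gamma$ acts on $D_i$ as multiplication by some $\lambda_i\in\C^*$. It acts on the fibres of the normal bundle of $D_i$ at $0$ and at $\infty$ by $\lambda_{i-1}^{-1}$ and $\lambda_{i+1}$. For an equivariant line bundle of degree $d$ on $D_i$, the ratio of these two weights is $\lambda_i^d$. Therefore
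$$
\prod_j\lambda_j^{D_i\cdot D_j}=1\qquad\text{for all } i.
$$
By (1), these equations define a finite subgroup of $(\C^*)^{13}$. Let $G_\C$ consist of the elements of $\Gamma$ that have all $\lambda_i=1$ and act trivially on $\Lambda/3\Lambda$. It has finite index and is torsion-free by Minkowski's lemma. Its elements have determinant one on $\Lambda$ and preserve the positive cone. The image is discrete since it preserves a lattice, and (2) follows.

\medskip
A power of $g_j$ preserves each boundary component of $Y_j$, so it lifts through all the blowups of corners. The lift acts on each boundary component by an automorphism of $\PP^1_\Z$ that fixes $0$ and $\infty$, that is, by $\pm1$. Its square fixes the boundary pointwise and hence lifts to $Y$. Taking a further power, we obtain an element $h_j\in G_\Z$ of infinite order that fixes $f_j$. It is not elliptic, because $G_\C$ is discrete. It is not loxodromic, because it fixes a nonzero isotropic vector. So $h_1$ and $h_2$ are parabolic with different fixed points, and sufficiently high powers of them generate a free group by the ping-pong lemma.
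\end{proof}

\begin{corollary}\label{entropy}
Every non-abelian subgroup of $G_\Z$ contains an element whose action on $\Pic(Y)$ has spectral radius greater than one. Such an element has positive entropy on $Y(\C)$.
\end{corollary}

\begin{proof}
The group $G_\Z$ has no nontrivial elliptic elements, and a subgroup of $\mathrm{PSL}_2(\C)$ whose nontrivial elements are all parabolic is abelian. So the subgroup contains a loxodromic element. By the theorems of Gromov and Yomdin, the entropy is the logarithm of the spectral radius on $H^2$, see \cite{Ca14}.
\end{proof}

\begin{rmk}
Producing positive entropy from two parabolic automorphisms is a standard device for complex surfaces, see \cite{Ca14}. The features of $Y$ that matter below are that these automorphisms are regular over $\Z$ and that $\Lambda$ has rank only four.
\end{rmk}

\section{Stabilizers of jets: the main argument}\label{sec.3}

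We use two classical results on three-manifolds. Scott's theorem \cite{Sc73} states that a three-manifold with finitely generated fundamental group contains a compact three-dimensional submanifold with the same fundamental group. Stallings' theorem \cite{St62} states that if the fundamental group of a compact three-manifold surjects onto $\Z$ with finitely generated kernel, then this kernel is the fundamental group of a compact real surface, possibly with boundary.

\begin{lemma}\label{chain}
Let $G$ be a torsion-free discrete subgroup of $\mathrm{PSL}_2(\C)$ that is not solvable. Let $H_1\supset H_2\supset\cdots$ be subgroups of $G$ such that
\begin{enumerate}
\item[(a)] each $H_k$ contains a normal subgroup $N_k$ of $G$ with $G/N_k$ nilpotent,
\item[(b)] for each $k$ there is an $l>k$ such that $H_l$ has infinite index in $H_k$.
\end{enumerate}
Then only finitely many of the $H_k$ are finitely generated.
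\end{lemma}

\begin{proof}
Suppose that $H_k$ and $H_l$ are finitely generated and that $H_l$ has infinite index in $H_k$. We claim that there is a surjection $H_k\to\Z$ whose kernel $K$ is finitely generated and contains $H_l$. In a finitely generated nilpotent group, a subgroup of infinite index has image of infinite index in the abelianization. Applying this to $H_l/N_l\subset H_k/N_l$, we get a surjection $H_k\to\Z$ with kernel $K\supset H_l$. The group $K/N_l$ is finitely generated, being a subgroup of a finitely generated nilpotent group. Since $N_l\subset H_l$, the group $K$ is generated by $H_l$ and finitely many further elements. This proves the claim.

\medskip
If the lemma fails, then by (b) there are finitely generated groups $H_k\supset H_l\supset H_m$ with both indices infinite. The group $H_k$ is the fundamental group of the manifold $\HH^3/H_k$. By the claim and the theorems of Scott and Stallings, $H_l$ is a subgroup of the fundamental group of a real surface. Being finitely generated, it is itself the fundamental group of a compact real surface $F$. By (a) it is not solvable, so $F$ is aspherical and has negative Euler characteristic.

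\medskip
Now apply the claim to $H_l\supset H_m$. We get a finitely generated normal subgroup $K'$ of $H_l$ with quotient $\Z$. It has infinite index in $\pi_1(F)$, so it is free. Hence $F$ is homotopy equivalent to the mapping torus of a homotopy equivalence of a finite graph. Such a mapping torus has Euler characteristic zero, which is a contradiction.
\end{proof}

The cone spanned by $(-1,0)$ and $(0,-1)$ belongs to the fan of $T$, and neither of its rays lies in $V$. It therefore gives an open subset $\Spec\Z[u,t]$ of $Y$, where $u=1/x$ and $t=1/y$. The boundary is $ut=0$ in this chart. Let $o$ be the corner $u=t=0$, and put
$$
w=t-2u.
$$
Then $u,w$ are also coordinates over $\Z$. The coefficient $2$ plays no role until the next section.

\begin{definition}
For $k\ge1$ let $I_k$ be the ideal sheaf on $Y_\C$ of the subscheme $w=u^k=0$ supported at $o$. For $R=\Z$ or $R=\C$, let $H_k(R)$ be the stabilizer of $I_k$ in $G_R$.
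\end{definition}

\begin{proposition}\label{prop.jets}
The groups $H_k(\Z)$ and $H_k(\C)$ are not solvable. For all sufficiently large $k$ they are not finitely generated.
\end{proposition}

\begin{proof}
We check the hypotheses of Lemma \ref{chain} for $G=G_R$ and $H_k=H_k(R)$. The group $G$ is torsion-free, discrete and not solvable by Proposition \ref{prop.Y}. Let $\mm$ be the maximal ideal of the local ring $\of$ of $Y_\C$ at $o$. Since $I_k=I_{k+1}+\mm^k$, the groups $H_k$ decrease.

\medskip
The group $G$ fixes both branches of $D$ at $o$ pointwise, so it acts trivially on $\mm/\mm^2$. Its image in the group of linear automorphisms of $\of/\mm^k$ is therefore unipotent, and in particular nilpotent. The kernel $N_k$ lies in $H_k$, because $\mm^k\subset I_k$. This proves (a) and shows that $H_k$ is not solvable.

\medskip
Let $L\subset Y_\C$ be the closure of the line $w=0$, that is, of the curve $x=2y$. On $T_\C$ the curves $x=cy$ with $c\in\C^*$ are translates of each other and pass through $o$. They meet the boundary only at corners, since $\pm(1,1)$ are not rays of the fan. So they avoid the points $p_v$, and $L^2>0$. The stabilizer of a class of positive square in the isometry group of $\Pic(Y)$ is finite. It follows that no nontrivial element of $G$ preserves $L$.

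\medskip
Take any $g\ne1$ in $H_k$. The intersection of the ideals $I_l$ in $\of$ is $(w)$, so $g\notin H_l$ for some $l>k$. In characteristic zero, a unipotent operator has the same invariant subspaces as each of its nonzero powers. Applying this to $I_l/\mm^l\subset\of/\mm^l$, we see that no nonzero power of $g$ lies in $H_l$. This proves (b).
\end{proof}

\section{Blowing up the jet and using the fibre at two}\label{sec.4}

Let $\pi\colon X_k\to Y$ be the composition of $k$ blowups of sections, defined as follows. The first center is $o$. Each later center is the intersection of the last exceptional divisor with the strict transform of the line $w=0$. Thus the center of the $(j+1)$-st blowup is the origin of the chart $\Spec\Z[u,w/u^j]$. The exceptional locus is a chain $R_1,\ldots,R_k$ of copies of $\PP^1_\Z$, with $R_j^2=-2$ for $j<k$ and $R_k^2=-1$.

\begin{lemma}\label{lift}
An automorphism of $Y$ lifts to an automorphism of $X_k$ if and only if it preserves $I_k$. The same holds for $Y_\C$ and $X_{k,\C}$.
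\end{lemma}

\begin{proof}
After $j<k$ blowups, the weak transform of $I_k$ is $(w/u^j,\,u^{k-j})$, and it is supported at the complex point of the next center. So an automorphism that preserves $I_k$ fixes each center in turn, and it lifts. Conversely, a lift preserves the exceptional chain and its only $(-1)$-curve, hence each $R_j$. It remains to note that $I_k=\pi_*\of(-\sum_j jR_j)$ over $\C$, since $u^aw^b$ has order $a+jb$ along $R_j$.
\end{proof}

We still have to control the automorphisms of $X_k$ that do not come from $Y$. For a blowup of a K3 surface this is done by the uniqueness of the minimal model, which fails for rational surfaces. The anticanonical system of $X_{k,\C}$ does not help either, since it is empty for $k\ge3$. We use the fibre in characteristic two instead.

\begin{thm}\label{thm.surface}
The scheme $X_k$ is smooth and projective of relative dimension two over $\Z$. The group $\Aut(X_k)$ contains $H_k(\Z)$ as a subgroup of finite index. It has elements of positive entropy, and for all sufficiently large $k$ it is not finitely generated.
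\end{thm}

\begin{proof}
Smoothness and projectivity hold by construction. Modulo $2$, the line $w=0$ becomes the boundary component $t=0$. So in the fibre over $\F_2$, each of the $k$ blowups is the blowup of a corner. Hence the reduced preimage $B$ of $D_{\F_2}$ in $X_{k,\F_2}$ is an anticanonical divisor, and all the curves $R_{j,\F_2}$ are among its components. The support of $B$ is negative definite by Proposition \ref{prop.Y}(1). Thus $B$ is the only effective anticanonical divisor of this fibre, and $\Aut(X_k)$ permutes its components.

\medskip
The kernel of this permutation action has finite index. An element $g$ of the kernel fixes the class of every $R_j$ in $\Pic(X_{k,\F_2})=\Pic(X_k)$. In each geometric fibre, $R_j$ is an irreducible curve of negative self-intersection, so $g$ preserves it there too. Therefore $\pi\circ g$ is constant on the fibres of $\pi$. Since $\pi$ is proper and $\pi_*\of_{X_k}=\of_Y$, the morphism $\pi\circ g$ factors through $\pi$. The same applies to $g^{-1}$, so $g$ is the lift of an automorphism of $Y$.

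\medskip
By Lemma \ref{lift}, the stabilizer of $I_k$ in $\Aut(Y)$ is thus a subgroup of finite index in $\Aut(X_k)$. It contains $H_k(\Z)$ with finite index, by Proposition \ref{prop.Y}(2). A subgroup of finite index in a finitely generated group is finitely generated, so the last assertion follows from Proposition \ref{prop.jets}. The same proposition shows that $H_k(\Z)$ is not abelian. By Corollary \ref{entropy} it contains an element of spectral radius greater than one on $\Pic(Y)\subset\Pic(X_k)$, and this element has positive entropy on $X_k(\C)$.
\end{proof}

\section{Constructing a threefold with the same property over $\C$}\label{sec.5}

In one more dimension we can single out the curves $R_j$ without leaving the complex fibre. We do this by blowing up a product, as in \cite{Le18,DOY22}.

\medskip
Let $k\ge3$. Let $\epsilon_j$ be the section $0$, $1$ or $\infty$ of $\PP^1_\Z$ according to whether $j$ is congruent to $0$, $1$ or $2$ modulo $3$. These three sections are disjoint, and only consecutive $R_j$ meet. So the curves $R_j\times\epsilon_j$ in $X_k\times\PP^1_\Z$ are pairwise disjoint and smooth over $\Z$. Let $\beta\colon W_k\to X_k\times\PP^1_\Z$ be their blowup, with exceptional divisors $F_1,\ldots,F_k$.

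\begin{thm}\label{thm.threefold}
The scheme $W_k$ is smooth and projective of relative dimension three over $\Z$, with rational fibres. For all sufficiently large $k$, the group $\Aut(W_{k,\C})$ is discrete and not finitely generated.
\end{thm}

\begin{proof}
The first statement holds by construction. From now on we work over $\C$. Let $h$ be the pullback of the class of a point of $\PP^1$. Every real divisor class on $W_k$ can be written as
$$
\xi=M+ah-\sum_je_jF_j,\qquad M\in\Pic(X_k)_\R.
$$
Pushing its square forward to $X_k\times\PP^1$, we get
$$
\beta_*(\xi^2)=(M^2)\,[\mathrm{pt}\times\PP^1]+\Big(2aM-\sum_je_j^2R_j\Big)\cdot h.
$$
Suppose that $\xi^2$ is numerically trivial. Then $M^2=0$ and $2aM=\sum_je_j^2R_j$. The intersection matrix of the $R_j$ is negative definite, so all $e_j$ vanish and $aM=0$. Hence the classes with numerically trivial square form the union of the line $\R h$ and the isotropic cone of $\Pic(X_k)_\R$. After projectivizing, this is the disjoint union of a point and a sphere of positive dimension. It follows that every automorphism $g$ of $W_k$ preserves the subspaces $\R h$ and $\Pic(X_k)_\R$.

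\medskip
A curve is contracted by $W_k\to X_k$ exactly when it is orthogonal to $\Pic(X_k)_\R$, and by $W_k\to\PP^1$ exactly when it is orthogonal to $h$. Both morphisms have connected fibres, so $g$ descends along both. Thus $g$ is the lift of a pair $(g',g'')\in\Aut(X_{k,\C})\times\mathrm{PGL}_2(\C)$, which must permute the centers $R_j\times\epsilon_j$. On a subgroup of finite index this permutation is trivial. In that case $g''$ fixes $0,1,\infty$ and is the identity, while $g'$ preserves each $R_j$ and so descends to $Y_\C$. Conversely, every automorphism of $Y_\C$ that lifts to $X_{k,\C}$ preserves each $R_j$ and lifts to $W_k$.

\medskip
By Lemma \ref{lift} and Proposition \ref{prop.Y}(2), the group $\Aut(W_{k,\C})$ therefore contains $H_k(\C)$ with finite index. In particular it is countable, so its identity component is trivial. For large $k$ it is not finitely generated, by Proposition \ref{prop.jets}.
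\end{proof}

\section{Further directions}\label{sec.6}

The following questions remain.

\medskip
\begin{itemize}
\item
Lemma \ref{chain} does not say how large $k$ must be. An explicit value would follow from generators of $G_\Z$ and their Taylor expansions at $o$. These would also give the Picard number $17+k$ of a concrete example.
\\[.2em]

\item
We do not know whether $\Aut(X_k)$ has finite index in $\Aut(X_{k,\C})$. An automorphism of the generic fibre need not extend to the fibre at two, and the proof of Theorem \ref{thm.surface} says nothing about those that do not.
\\[.2em]

\item
Our argument gives no example over a finite field. There every jet has a finite orbit, so condition (b) of Lemma \ref{chain} fails.
\\[.2em]

\item
We have made no attempt to minimize the Picard number or the entropy in Corollary \ref{entropy}. One may ask which Salem numbers occur as spectral radii of automorphisms of smooth projective surfaces over $\Z$.
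\end{itemize}

\end{document}
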